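\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}[thm]{Main Theorem}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem*{xrem}{Remark}
\numberwithin{equation}{section}

\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cK{\mathcal{K}}
\def\C{\mathbb{C}}
\def\Chat{\hat{\mathbb C}}
\def\D{\mathbb{D}}
\def\id{\mathrm{id}}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Parabolic surgery for all Newton maps]{Parabolic surgery and its inverse for all rational Newton maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Ha\"issinsky's parabolic surgery can be performed on the Newton map of every polynomial, with no assumption on critical orbits, and that every Newton map of a transcendental function $pe^q$ is the image of a polynomial Newton map under such a surgery. In particular, the Goldberg--Milnor conjecture holds for the parabolic fixed point at infinity of every rational Newton map. The main tool is an exponential area estimate that allows arbitrary critical recurrence.
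\end{abstract}

\maketitle

\section{Introduction}

For polynomials $p$ and $q$, the \emph{Newton map} of $pe^q$ is the rational function
\[
N_{pe^q}(z)=z-\frac{p(z)}{p'(z)+p(z)q'(z)}.
\]
We always assume that its degree $d$ is at least $2$. The roots of $p$ are attracting fixed points. If $q$ is constant, we write $N_p$, and $\infty$ is a repelling fixed point. If $n=\deg q\ge1$, then $\infty$ is parabolic and has $n$ immediate basins.

An \emph{access} to $\infty$ in an immediate basin is a homotopy class of curves in that basin tending to $\infty$. It is \emph{invariant} if the Newton map preserves it. The immediate basin of each root has at least one invariant access. Each immediate basin of $\infty$ has a distinguished one, the \emph{dynamical access}, along which forward orbits converge.

\begin{defin}[Marking]
An \emph{$n$-marking} of $N_p$, where $1\le n\le d$, consists of distinct roots $\xi_1,\dots,\xi_n$ of $p$ and one invariant access to $\infty$ in the immediate basin of each of them.
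\end{defin}

\begin{defin}[Surgery map]\label{Def:Surgery}
Let $N_p$ be $n$-marked. Let $\cA$ be the union of the basins of the marked roots and $\cA^\circ$ the union of their immediate basins. Let $N_{\tilde pe^{\tilde q}}$ have the same degree as $N_p$, with $\deg\tilde q=n$. A \emph{surgery map} from $N_p$ to $N_{\tilde pe^{\tilde q}}$ is a David homeomorphism $\phi$ of $\Chat$ such that
\begin{enumerate}[(a)]
\item $\phi\circ N_p=N_{\tilde pe^{\tilde q}}\circ\phi$ outside $\cA^\circ$, and $\phi(J(N_p))=J(N_{\tilde pe^{\tilde q}})$;
\item $\phi$ fixes $\infty$ and sends $\cA$ onto the whole parabolic basin of $\infty$;
\item $\bar\partial\phi=0$ almost everywhere outside $\cA$, so that $\phi$ is conformal on the interior of $\Chat\setminus\cA$;
\item $\phi$ sends the $n$ marked accesses to the $n$ dynamical accesses.
\end{enumerate}
\end{defin}

K.~Mamayusupov \cite{Ma1} constructed a surgery map for every marked \emph{postcritically finite} $N_p$. The resulting Newton map is \emph{postcritically minimal}. This means that its Fatou set consists of superattracting basins and the basin of $\infty$, that critical orbits outside the basin of $\infty$ are finite, that each immediate basin of $\infty$ contains a single critical point, and that every critical orbit entering such an immediate basin enters at this point. In \cite{Ma2} he proved that this gives a bijection between the two classes.

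The construction rests on the parabolic surgery of P.~Ha\"issinsky \cite{Ha1}, \cite[Section~9.3]{BF}. That method applies when no recurrent critical orbit accumulates at the repelling point that is to become parabolic. The related results of Ha\"issinsky and Tan Lei \cite{HT} and of Lyubich, Merenkov, Mukherjee and Ntalampekos \cite{LMMN} assume weak hyperbolicity and subhyperbolicity, respectively.

In the opposite direction, Goldberg and Milnor \cite{GM} conjectured, originally for polynomials, that a parabolic basin can be made attracting by a small perturbation that preserves the topological dynamics on the Julia set. This is known for geometrically finite maps, by work of Ha\"issinsky \cite{Ha2}, Kawahira \cite{Ka}, and Cui and Tan Lei \cite{CT}. Recently N.~Gao, Y.~Gao and W.~Peng proved it for rational maps with Cantor Julia sets \cite{GGP1} and for their class of simple parabolic maps \cite{GGP2}.

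For Newton maps we remove all conditions on critical orbits, in both directions.

\begin{mainthm}[Parabolic surgery and its inverse]\label{Thm:Main}
\leavevmode
\begin{enumerate}[(I)]
\item For every $n$-marked Newton map $N_p$ of a polynomial there exist a Newton map $N_{\tilde pe^{\tilde q}}$ with $\deg\tilde q=n$ and a surgery map from $N_p$ to $N_{\tilde pe^{\tilde q}}$. If $N_p$ is postcritically finite, then $N_{\tilde pe^{\tilde q}}$ can be taken postcritically minimal.
\item Let $N_{pe^q}$ be any Newton map with $n=\deg q\ge1$. For every sufficiently large integer $m$ there exist an $n$-marked Newton map $N_{p_m}$ of a polynomial, whose marked roots have multiplicity $m$, and a surgery map $h_m$ from $N_{p_m}$ to $N_{pe^q}$. Moreover, $h_m\to\id$ and $N_{p_m}\to N_{pe^q}$ uniformly on $\Chat$ as $m\to\infty$.
\end{enumerate}
\end{mainthm}

\begin{xrem}
Critical orbits may be dense in the Julia set. The maps may have Cremer points or Siegel disks, be infinitely renormalizable, or have Julia sets of positive area. Part~(II) contains the Goldberg--Milnor statement for the fixed point $\infty$ of every $N_{pe^q}$. We do not address uniqueness of $N_{p_m}$.
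\end{xrem}

The theorem transfers topological results from Newton maps of polynomials to all rational Newton maps. For example, X.~Wang, Y.~Yin and J.~Zeng \cite[Theorem~1.1]{WYZ} proved the following when $q$ is constant.

\begin{cor}\label{Cor:LC}
Let $A$ be an immediate basin of a root or of $\infty$ for a Newton map $N_{pe^q}$ of degree at least $3$. Then $\partial A$ is locally connected. It is a Jordan curve if and only if $N_{pe^q}|_A$ has degree $2$.
\end{cor}

\emph{Overview of the paper.} In Section~\ref{Sec:Dynamics} we construct puzzle neighborhoods of $\infty$ for all rational Newton maps. In Section~\ref{Sec:Area} we estimate the area of the set of points that jump into these neighborhoods. Instead of controlling all pullbacks of one neighborhood, as in \cite{Ha1,Ma1}, we compare each scale with the next, and this involves only pullbacks of bounded degree. Section~\ref{Sec:Surgery} contains the two surgeries. For the inverse one, we apply the area estimate in the deformed conformal structure and use a continuity argument. The Main Theorem is proved in Section~\ref{Sec:Proof}.

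\emph{Notations.} We write $f^{\circ k}$ for iterates, $f^{-k}$ for full preimages and $J(f)$ for the Julia set. Distances and areas are spherical unless stated otherwise, and $\dist(\phi,\id)$ is the uniform distance. For $w\in\C$ and $M>0$ put
\[
\|w\|=\max(|\re w|,|\im w|),\qquad \Pi_M=\{w:\re w\le-M\ \text{ or }\ |\im w|\ge M\}.
\]

\section{Dynamical properties of Newton maps near infinity}\label{Sec:Dynamics}

We use the following known results.

\begin{thm}\label{Thm:Known}
\leavevmode
\begin{enumerate}[(a)]
\item \cite{RS} A rational function of degree at least $2$ has the form $N_{pe^q}$ if and only if each finite fixed point has multiplier $(m-1)/m$ for some integer $m\ge1$. This integer is its multiplicity as a root of $p$.
\item \cite{Sh} All Fatou components of $N_{pe^q}$ are simply connected.
\end{enumerate}
\end{thm}

In this section and the next, $f=N_{pe^q}$ has degree $d\ge2$, and $n=\deg q\ge0$. The fixed point $\infty$ has multiplicity $n+1$, so
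\begin{equation}\label{Eq:Count}
d=n+\#\{\text{distinct roots of }p\}.
\end{equation}
Thus the fixed points have $d$ immediate basins in all. Let $\cB$ be the union of their full basins, and let $g$ be the local inverse of $f$ fixing $\infty$.

\begin{defin}[Spoke]
A \emph{spoke} of an immediate basin $A$ is a closed Jordan domain $S\subset A\cup\{\infty\}$ with $\infty\in\partial S$ such that $f(S)\subset S$, the sets $f^{-1}(S)$ and $S$ coincide near $\infty$, and every orbit in $A$ enters the interior of $S$.
\end{defin}

Suppose that $A$ is attracting. A Riemann map conjugates $f|_A$ to a Blaschke product fixing $0$. Take the union of a disk $\{|z|\le r\}$, with $r$ close to $1$, and a short sector of opening $\pi/2$ in the linearizing coordinate at a fixed point on $\partial\D$. Transport this set to $A$. The fundamental pieces of the sector have bounded hyperbolic diameter and leave every compact subset of $A$, so their spherical diameters tend to $0$. Each piece is mapped to an adjacent one. Hence the pieces accumulate only at fixed points in $J(f)$, that is, at $\infty$, and we obtain a spoke. In attracting basins we allow any spoke whose end at $\infty$ is, as here, a sector in a conformal coordinate in which $f$ is multiplication by a positive number.

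Suppose that $A$ is parabolic. For large $M$ the inverse $\iota$ of a Fatou coordinate is univalent on a neighborhood of $\Pi_M$, satisfies $f(\iota(w))=\iota(w-1)$, and tends to $\infty$ as $w\to\infty$. Indeed, $\iota$ is defined on a wide sector around the negative axis, and it extends to $\{|\im w|\ge M\}$ by iterating $g$ in the two adjacent repelling petals \cite[\S10]{Mi}. We fix one $M$ for all parabolic immediate basins and use the spokes $\iota(\Pi_M)\cup\{\infty\}$.

Choose one spoke in each immediate basin and let $X_0$ be their union. Near $\infty$, the complement of $X_0$ consists of $d$ sectors. Each is preserved by $g$, and $g^{\circ j}\to\infty$ uniformly on it; when $n\ge1$, this is because the sectors lie in repelling petals.

\begin{defin}[Faces and corners]
For $t\ge0$, let $X_t$ be the component of $f^{-t}(X_0)$ containing $X_0$. A \emph{face} of $X_t$ is a component of its complement. Faces are simply connected, and their Riemann parametrizations extend continuously to $\overline\D$. A \emph{corner} of a face is a point of its ideal boundary circle that lies over an iterated preimage of $\infty$.
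\end{defin}

The sets $X_t$ increase, and $X_{t+1}$ is a component of $f^{-1}(X_t)$. Let $x\in X_t$. If $x\in\cB$, then $x$ is interior to $X_m$ for large $m$. Otherwise $f^{\circ t}(x)=\infty$, and $X_m$ coincides with $X_t$ near $x$ for each $m\ge t$. So a corner of a face of $X_t$ is also a corner of exactly one face of $X_m$. The map $f$ sends corners to corners and fixes each of the $d$ corners at $\infty$.

The next lemma is a variant of the fixed point count in \cite[Theorem~4.8]{RS}.

\begin{lem}\label{Lem:Count}
Let $F$ be a face of $X_t$ with $\ell\ge0$ corners at $\infty$. If a component $W$ of $f^{-1}(F)$ is contained in $F$, then $\deg(f|_W)\le\ell$.
\end{lem}

\begin{proof}
Let $\psi:F\to\D$ be conformal and put $u=\psi\circ f\circ\psi^{-1}$. By Rouch\'e's theorem, for $0<r<1$ the equation $u(z)=rz$ has $\deg(f|_W)$ solutions in $\psi(W)$, counted with multiplicity. Any limit of solutions as $r\to1$ lies over a fixed point of $f$ in $\overline F$. The roots are interior to $X_0$, so such a limit is a corner $a$ at $\infty$.

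By reflection, $u$ extends to a conformal germ fixing $a$. The iterates of its inverse converge to $a$ uniformly on a half-neighborhood of $a$, hence on a full one. Thus $|u'(a)|>1$, and $a$ is a simple zero of $u(z)-z$. So at most one solution tends to $a$.
\end{proof}

For Newton maps of polynomials, results of the following kind are proved in \cite{DMRS,DLSS,WYZ}. We need the parabolic case too, and give a proof that covers both. Let $P_t$ be the union of the faces of $X_t$ that have a corner at $\infty$.

\begin{prop}[Faces at infinity]\label{Prop:Faces}
The sets $P_t$ shrink to $\infty$ as $t\to\infty$, and there is $\nu\ge2$ such that for all $t\ge\nu$:
\begin{enumerate}[(a)]
\item $P_t$ consists of $d$ faces, and $f:P_{t+1}\to P_t$ is a conformal isomorphism;
\item $f^{-1}(X_t)=X_{t+1}$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a corner at $\infty$, and let $F_m$ be the face of $X_m$ with this corner. These faces decrease. Take $t$ so large that all $F_m$ with $m\ge t$ contain the same critical values and have the same $\ell\ge1$ corners at $\infty$. Call a corner of $F_t$ \emph{persistent} if it is a corner of all these $F_m$. The image of a persistent corner is persistent.

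Identify $F_t$ with $\D$, and let $\cK$ be the intersection of the closures of the $F_m$ in $\overline\D$. This is a continuum containing all critical values in $F_t$. By the remarks preceding Lemma~\ref{Lem:Count}, $\cK\cap\partial\D$ is the set of persistent corners.

The components of $f^{-1}(X_t)$ inside $F_{t+1}$ are compact and finite in number. Hence one component $W\subset F_{t+1}$ of $f^{-1}(F_t)$ contains a collar of the boundary of $F_{t+1}$. So $f$ induces a covering from the ideal boundary of $F_{t+1}$ to that of $F_t$, of degree at most $\ell$ by Lemma~\ref{Lem:Count}. In the same way, $f(\partial F_{m+1})\subset\partial F_m$ for all $m$.

The common corners of $F_{t+1}\subset F_t$ have the same cyclic order on the two circles. Those at $\infty$ cut each circle into $\ell$ open arcs. The image of each arc of $F_{t+1}$ runs over the corresponding arc of $F_t$ and makes some number of additional full turns. There are at most $\ell-1$ additional turns in all. Therefore some arc $I'$ is mapped homeomorphically onto the corresponding arc $I$.

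A persistent corner in $I$ would belong to $I'$, so its image would again be a persistent corner in $I$. After $t$ steps we would find a corner at $\infty$ in $I$, which is impossible. Hence $I\cap\cK=\emptyset$. Let $\Omega$ be the component of $\D\setminus\cK$ adjacent to $I$. It is simply connected and contains no critical value. So the inverse branch of $f$ that takes $I$ to $I'$ extends to a branch $\hat g$ on $\Omega$. It agrees with $g$ along $I$ near both endpoints.

We claim that $\hat g(\Omega)\subset\Omega$. The domain $\hat g(\Omega)$ misses $X_t$ and meets $\Omega$ near the ends of $I$, so it lies in $F_t$. If the claim fails, it contains a point $z\in\partial\Omega\cap\cK$. Every neighborhood of $z$ meets $\partial F_m$ for all large $m$. Since $f(\partial F_{m+1})\subset\partial F_m$, we get $f(z)\in\cK$. This contradicts $f(z)\in\Omega$.

Let $a$ be an endpoint of $I$ and let $x\in I$ be close to it. Let $Y\subset\Omega$ be a thin one-sided neighborhood of the subarc from $x$ to $g(x)$. Then $\hat g=g$ on $Y$, and $g(Y)$ meets $Y$. By induction and the identity theorem, $\hat g^{\circ j}=g^{\circ j}$ on $Y$. Thus $\hat g^{\circ j}\to a$ on $Y$, and by Montel's theorem on all of $\Omega$. This applies to both endpoints of $I$, so they coincide. Consequently $\ell=1$ and $\cK\cap\partial\D=\{a\}$.

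By Lemma~\ref{Lem:Count}, $f:W\to F_t$ is now conformal. So $W$ is simply connected and equals $F_{t+1}$. The same holds for all larger $t$, which proves (a). The inverse $F_t\to F_{t+1}$ extends $g$. Its iterates tend to $\infty$ uniformly near the corner $a$, and hence uniformly on compact subsets of $F_t$. Since $\cK\cap\partial\D=\{a\}$, some $F_m$ is covered by a small neighborhood of $a$ and a compact set. Therefore its images $F_{m+j}$ shrink to $\infty$.

For (b), suppose that a face $F$ of $X_{t+1}$ contains a component of $f^{-1}(X_t)$. This component is mapped onto $X_t$. As $f$ is open, $F$ meets, and therefore contains, a preimage component of every face of $X_t$. In particular it contains a component of $f^{-1}(F)$. By Lemma~\ref{Lem:Count}, $F$ has a corner at $\infty$. Then $f(F)$ misses $X_t$ by (a), a contradiction.
\end{proof}

Choose a neighborhood $O_\infty$ of $\infty$ on which $f$ is injective and in which $f^{-1}(X_0)$ coincides with $X_0$. Choose an open neighborhood $O$ of the finite poles whose closure misses $X_0\cup\overline{O_\infty}$. We may assume that $\overline{P_\nu}\subset O_\infty$.

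For $t\ge\nu$, let $Z_t\subset X_0$ consist of $\infty$ and the following relatively open \emph{tail} of each spoke. In an attracting spoke, the tail for $t=\nu$ is a short truncated sector, and the tail for general $t$ is its image under $g^{\circ(t-\nu)}$. In a parabolic spoke, the tail is
\[
\iota(\{w\in\Pi_M:\|w\|>t+c_0\}),\qquad\text{where } c_0\ge M+2 .
\]
We take the tails for $t=\nu$ so short that their sides border the $d$ sectors of $P_\nu$ at $\infty$. Pulling back by $g$, the same holds for all $t$. Put
\[
V_t=P_t\cup Z_t .
\]
This set consists of $d$ faces and $d$ tails, glued cyclically along arcs ending at $\infty$. So it is a simply connected open neighborhood of $\infty$. The $V_t$ decrease and shrink to $\infty$. Increasing $\nu$, we assume that $\overline{V_\nu}\subset O_\infty$ and $f^{-1}(V_\nu)\subset O_\infty\cup O$. Fix $L_1\ge1$ with $\overline{V_{\nu+L_1}}\subset V_\nu$.

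We shall use three facts repeatedly.
\begin{enumerate}
\item[(F1)] If $Y$ is connected and $f^{\circ k}(Y)$ misses $X_0$, then $Y$ lies in one face of $X_t$ for every $t\le k$.
\item[(F2)] $f^{\circ j}(P_t)=P_{t-j}\subset O_\infty$ for $0\le j\le t-\nu$.
\item[(F3)] If a simply connected domain misses $X_\nu$, then all components of its iterated preimages are simply connected.
\end{enumerate}
The last one follows from the maximum principle, since by Proposition~\ref{Prop:Faces}(b) the iterated preimage components of faces of $X_\nu$ are faces, and so are simply connected.

\section{The area estimate}\label{Sec:Area}

\begin{defin}[Arrival]
A point $z$ \emph{arrives} in $V_t$ at time $k\ge0$ if $f^{\circ k}(z)\in V_t$ and either $k=0$ or $f^{\circ(k-1)}(z)\in O$. Let $U_t$ be the set of points of $\cB$ that arrive in $V_t$ at some time.
\end{defin}

The sets $U_t$ are open and decreasing. They have the following properties.
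\begin{enumerate}
\item[(A1)] If $Y$ is connected, $f^{\circ k}(Y)\subset V_t$, and one point of $Y$ arrives in $V_t$ at time $k$, then all do.
\item[(A2)] If $z\in\cB$ and the first point of its orbit in $X_0$ belongs to $Z_t$, then $z\in U_t$.
\item[(A3)] Every compact subset of $\cB$ misses $U_t$ for large $t$. Hence $\Area U_t\to0$.
\end{enumerate}
The first two follow from the choice of $O$ and $O_\infty$. For the third, a compact subset of $\cB$ is mapped into $X_0$ after finitely many steps and never visits $O$ afterwards.

Our first lemma adapts the usual degree bound for first landing maps to puzzle pieces. Some care is needed because $\partial V_t$ may contain preimages of $\infty$.

\begin{lem}\label{Lem:Degree}
There is $d_0$ such that the following holds for all large $t$. Suppose that $z$ arrives in $V_t$ at time $k$ and at no more than $\nu$ earlier times. Then the component $W$ of $f^{-k}(V_t)$ containing $z$ is simply connected, and $\deg(f^{\circ k}|_W)\le d_0$.
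\end{lem}

\begin{proof}
Assume $k\ge1$ and put $W_j=f^{\circ j}(W)$. By (A1), $W_{k-1}\subset O$. By (F1), $W_j$ lies in a face of $X_{k-1-j}$ for $j<k$. For large $t$, the domain $V_t$ contains no finite critical value of $f^{\circ(\nu+1)}$. So $W_j$ is simply connected for $k-j\le\nu+1$, and then for all $j$ by (F3).

Suppose that some point of $W$ arrives in $V_t$ at a time $j<k$. Then $W_j$ meets $P_t$, so $k-1-j>t-\nu$ by (F2). If moreover $k-1-j\ge t$, then $W_j\subset P_t$, and $z$ also arrives at time $j$. Only $\nu-1$ values of $j$ satisfy the first inequality and not the second. Hence each point of $W$ arrives in $V_t$ at most $2\nu$ times up to time $k$.

Let a critical point $c$ lie in $W_{j_1},\dots,W_{j_s}$, where $j_1<\dots<j_s<k$. Write $c=f^{\circ j_1}(z')$ with $z'\in W$. Then $z'$ arrives in $V_t$ at each of the times $j_1+k-j_i\le k$, so $s\le2\nu$. If $W_j$ contains no critical point, then $f:W_j\to W_{j+1}$ is conformal. We can take $d_0=d^{2\nu(2d-2)}$.
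\end{proof}

\begin{lem}\label{Lem:Shadow}
Let $L\ge\nu$ and $t'\ge L+\nu$. Let $Y$ be connected, and suppose that $f^{\circ k}(Y)$ misses $X_0\cup P_L$. If some point of $Y$ arrives in $V_{t'}$ at a time $j\le k$, then every point of $Y$ arrives in $V_{t'-L}$ at time $j$.
\end{lem}

\begin{proof}
The set $f^{\circ j}(Y)$ misses $X_0$, so it contains a point of $P_{t'}$. By (F2) this point stays in $P_L$ for $t'-L$ steps. Hence $k-j>t'-L$. By (F1), $f^{\circ j}(Y)\subset P_{t'-L}$, and (A1) applies.
\end{proof}

The following is the key estimate. The forward surgery needs only the case $\phi=\id$.

\begin{prop}[Decay of area]\label{Prop:Area}
There are $\epsilon>0$ and integers $L,t_0\ge\nu$, and for each $\kappa>0$ a number $\theta<1$, with the following property. Let $\phi$ be a quasiconformal homeomorphism of $\Chat$ such that $\dist(\phi,\id)\le\epsilon$ and $\phi\circ f\circ\phi^{-1}$ is holomorphic outside $\phi(X_0)$. Let $t\ge t_0$ and $t'\ge t+L$. Assume that
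\begin{enumerate}
\item[$(*)$] in the hyperbolic metric of $\phi(V_t)$, the set $\phi(Z_t\setminus Z_{t'})$ contains a disk of radius $\kappa$ whose center is within distance $1/\kappa$ of every point of $\phi(V_{t'-L})$.
\end{enumerate}
Then $\Area\phi(U_{t'})\le\theta\Area\phi(U_t)$.
\end{prop}

\begin{proof}
\emph{Choice of constants.} Let $\Lambda$ be the closure of the set of points of $\cB\setminus P_\nu$ whose orbits visit $O$. It does not contain $\infty$, since $X_0\cup P_\nu$ is a neighborhood of $\infty$. Every other point of $X_0$ eventually enters the interior of $X_0$, and so has a neighborhood whose orbit avoids $O$. Hence $\Lambda\cap X_0=\emptyset$.

Choose $r>0$ and $L\ge\nu$ such that each ball $B(y,r)$ with $y\in\Lambda$ misses $X_0\cup P_L$ and contains at most one critical value of $f^{\circ\nu}$. Since $\Lambda\subset\overline\cB$ is compact, there are finitely many closed disks in $\cB$ such that each $B(y,r/2)$ contains one of them. By (A3), we can choose $t_0$ so that these disks miss $U_{t_0}$ and Lemma~\ref{Lem:Degree} holds for $t\ge t_0$. Fix also a disk $D_0\subset X_0\setminus V_\nu$. Let $\epsilon$ be much smaller than the radii of all these disks.

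\smallskip
\emph{Claim.} For each $z\in U_{t'}$ there are a time $s\ge0$, simply connected domains $Y\ni z$ and $Y'$, and a set $H\subset Y'$ such that
\begin{enumerate}[(i)]
\item $f^{\circ s}:Y\to Y'$ is proper of degree at most $d_1=d_0d^{2\nu}$, and $f^{\circ j}(Y)$ misses $X_0$ for $j<s$;
\item $Y\cap f^{-s}(H)\subset U_t\setminus U_{t'}$;
\item in the hyperbolic metric of $\phi(Y')$, the set $\phi(H)$ contains a disk of radius $\kappa'$ centered within distance $1/\kappa'$ of $\phi(f^{\circ s}(z))$.
\end{enumerate}
Here $\kappa'>0$ depends only on $f$ and $\kappa$.

\smallskip
Let $k$ and $k'\ge k$ be the first times at which $z$ arrives in $V_t$ and in $V_{t'-L}$, respectively. Put $y=f^{\circ k}(z)$. If $k'>k$, then the orbit of $y$ visits $O$, so $y\in P_t$.

\emph{Case 1: $k'\le k+t$.} Take $s=k'$, $Y'=V_t$ and $H=Z_t\setminus Z_{t'}$. Let $Y$ be the component of $f^{-s}(V_t)$ containing $z$. By (F2), $z$ arrives in $V_t$ at most $\nu$ times before time $s$. So Lemma~\ref{Lem:Degree} gives (i), and $(*)$ gives (iii).

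Every point of $Y\cap f^{-s}(H)$ lies in $\cB$ and arrives in $V_t$ at time $s$. It does not arrive in $V_{t'}$ before time $s$, by Lemma~\ref{Lem:Shadow} applied to $f^{\circ(s-1)}(Y)\subset O$ and the minimality of $k'$. It does not arrive there at time $s$ or later, because $H\subset X_0\setminus V_{t'}$. This proves (ii).

\emph{Case 2: $k'>k+t$.} Let $i$ be the least integer with $i\ge t$ and $y'=f^{\circ i}(y)\notin P_\nu$. Since $f^{\circ(k'-1)}(z)\in O$, it exists, $k+i<k'$, and $y'\in\Lambda$. Take $s=k+i$ and $Y'=B(y',r)$, and let $H\subset B(y',r/2)$ be one of the chosen disks. Then (iii) holds by the choice of $\epsilon$.

Let $Y$ be the component of $f^{-s}(Y')$ containing $z$, and put $Y_j=f^{\circ j}(Y)$. These domains are simply connected: by the choice of $r$ when $s-j\le\nu$, and by (F1) and (F3) otherwise. Since $i\ge t$, (F1) gives $Y_k\subset P_t$. Thus $\deg(f^{\circ k}|_Y)\le d_0$ by Lemma~\ref{Lem:Degree}.

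If $0\le j\le i-\nu$ and $f^{\circ j}(y)\in P_\nu$, then $Y_{k+j}\subset P_\nu$ by (F1), and $f$ is injective on it. By (F2) and the choice of $i$, an index $j<i$ with $f^{\circ j}(y)\notin P_\nu$ satisfies $t-\nu<j<t$. So at most $2\nu$ of the steps from $Y_k$ to $Y'$ fail to be injective. This proves (i).

Every point of $Y\cap f^{-s}(H)$ lies in $\cB$ and arrives in $V_t$ at time $k$. It does not arrive in $V_{t'}$ up to time $s$, by Lemma~\ref{Lem:Shadow} and $s<k'$. It does not arrive there later, because $H$ misses $U_{t'}$. This proves (ii) and the claim.

\smallskip
\emph{Covering argument.} The domains $Y$ and the set $U_t$ omit $D_0$, so their images under $\phi$ omit a fixed smaller disk. We use a Euclidean coordinate with its pole at the center of that disk. Euclidean and spherical areas are then comparable on $\phi(U_t)$.

By (i), the map $\phi\circ f^{\circ s}\circ\phi^{-1}:\phi(Y)\to\phi(Y')$ is holomorphic. In Riemann coordinates centered at $\phi(z)$ and its image, it is a Blaschke product of degree at most $d_1$ fixing $0$. The moduli of the preimages of a point $b\in\D$ have product $|b|$, so one of them is at most $|b|^{1/d_1}$. Apply this to the center of the disk in (iii). By the Schwarz lemma and (ii), $\phi(U_t\setminus U_{t'})$ contains a hyperbolic disk of $\phi(Y)$ of radius $\kappa'$ at bounded distance from $\phi(z)$.

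By Koebe's theorem there is therefore a Euclidean disk centered at $\phi(z)$ in which $\phi(U_t\setminus U_{t'})$ has density at least $c=c(f,\kappa)>0$. These disks have bounded radii. By Vitali's covering lemma, there is a disjoint subfamily whose fivefold enlargements cover $\phi(U_{t'})$. Hence
\[
\Area\phi(U_{t'})\le C\Area\phi(U_t\setminus U_{t'})
\]
with $C=C(f,\kappa)$. Take $\theta=C/(1+C)$.
\end{proof}

\begin{cor}\label{Cor:Area}
If $f$ is the Newton map of a polynomial, then $\Area U_t\le Ce^{-\alpha t}$ for some $C,\alpha>0$.
\end{cor}

\begin{proof}
Take $\phi=\id$ and $t'=t+L+L_1$. For $t=\nu$, condition $(*)$ holds with some $\kappa$, because $V_{\nu+L_1}\Subset V_\nu$. All spokes are attracting, so $g$ maps $V_t$ conformally onto $V_{t+1}$ and $Z_t$ onto $Z_{t+1}$. Thus $(*)$ holds for all $t$ with the same $\kappa$. Now iterate Proposition~\ref{Prop:Area}.
\end{proof}

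\section{Parabolic surgery and its inverse}\label{Sec:Surgery}

A Beltrami coefficient $\mu$, with dilatation $K_\mu=(1+|\mu|)/(1-|\mu|)$, satisfies the \emph{David condition} if there are $C,\alpha>0$ such that
\begin{equation}\label{Eq:David}
\Area\{K_\mu>K\}\le Ce^{-\alpha K}\qquad\text{for all }K\ge1.
\end{equation}
A \emph{David homeomorphism} is an orientation preserving homeomorphism of class $W^{1,1}_{\rm loc}$ whose Beltrami coefficient satisfies \eqref{Eq:David}.

\begin{thm}\label{Thm:David}
\leavevmode
\begin{enumerate}[(a)]
\item \cite{Da}, \cite[Theorems~20.6.2 and~20.4.19]{AIM} Every $\mu$ on $\Chat$ satisfying \eqref{Eq:David} is the Beltrami coefficient of a David homeomorphism of $\Chat$. Two David homeomorphisms on an open set with the same coefficient differ by postcomposition with a conformal map.
\item \cite[Proposition~2.5]{LMMN} If $\phi$ is David and $\phi_0$ is quasiconformal, then $\phi\circ\phi_0$ is David on relatively compact open subsets of its domain.
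\item \cite{Tu} A sequence of David homeomorphisms of $\Chat$ that fix $0,1,\infty$ and satisfy \eqref{Eq:David} with common constants has a subsequence converging uniformly to a David homeomorphism.
\end{enumerate}
\end{thm}

Both surgeries use the following form of Ha\"issinsky's model map \cite{Ha1}, \cite[Lemma~9.20]{BF}.

\begin{lem}\label{Lem:Model}
There is an orientation preserving, locally bi-Lipschitz homeomorphism $\chi:\C\to\C$ such that
\begin{enumerate}[(a)]
\item $\chi(x)=\log x$ when $|x|\ge e^{-3}$ and $|\arg x|\le2$;
\item $\|\chi(x)\|=\log|x|$ when $|x|\ge e^4$;
\item the dilatation of $\chi$ at $x$ is at most $C_0(1+\log^+|x|)$, for a constant $C_0$.
\end{enumerate}
\end{lem}

\begin{proof}
For $s\ge4$, formula (a) sends an arc of the circle $|x|=e^s$ to the segment $[s-2i,s+2i]$. Send the rest of the circle at constant speed onto the rest of the square $\|w\|=s$. In the coordinate $\log x=s+i\vartheta$, the $\vartheta$-derivative is tangent to the square and has size comparable to $s$. The $s$-derivative is bounded and has normal component $1$. So the dilatation is $O(s)$. The remaining regions in the source and the target are bounded Lipschitz Jordan domains, and the bi-Lipschitz boundary map extends over them.
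\end{proof}

Put $\Sigma=\chi^{-1}(\Pi_1)=\C\setminus\{|x|>1/e,\ |\arg x|<1\}$. For $0<\tau\le1$ we have $e^{-\tau}\Sigma\subset\Sigma$ and $\Pi_1-\tau\subset\Pi_1$, and
\begin{equation}\label{Eq:Conj}
\chi(e^{-\tau}x)=\chi(x)-\tau\qquad\text{on a neighborhood of }\C\setminus\operatorname{int}\Sigma .
\end{equation}

In both directions we change $f$ only inside some spokes, obtaining a continuous map $G$ that sends $S\setminus\{\infty\}$ into itself for each such spoke $S$. We call $G$ a \emph{modification} of $f$. To \emph{spread} a Beltrami coefficient given on these spokes means to pull it back to their full basins by the first entry map of $f$, and to set it equal to $0$ elsewhere. The result is $f$-invariant outside these spokes.

\subsection*{From attracting to parabolic}
Let $N_p$ be marked. We first normalize the marked immediate basins, as is done in \cite{Ma1} for postcritically finite maps. For $k\ge2$ and $0<b<\frac{k-1}{k+1}$, the Blaschke product $(z^k+b)/(1+bz^k)$ has an attracting fixed point in $(0,1)$. Its multiplier tends to $0$ and to $1$ at the two ends of the range of $b$. Let $B_k$ be such a product with multiplier $1/2$, and let $\alpha_k$ be its attracting fixed point.

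Let $A$ be a marked immediate basin, of degree $k$, and let $\psi:A\to\D$ be a Riemann map sending the root to $0$. The invariant accesses in $A$ correspond to the fixed points on $\partial\D$ of the Blaschke product $E=\psi\circ N_p\circ\psi^{-1}$; see \cite{BFJK}. Near $\partial\D$, both $E$ and $B_k$ are quasiconformally conjugate to $z^k$, as one sees by lifting a diffeomorphism between fundamental annuli. The rotations commuting with $z^k$ permute its fixed points on $\partial\D$ transitively. So there is a quasiconformal homeomorphism $\eta$ of $\D$, with $\eta(0)=0$, that conjugates $E$ to $B_k$ near $\partial\D$ and sends the marked fixed point to $1$.

In each marked $A$, replace $N_p$ by $(\eta\circ\psi)^{-1}\circ B_k\circ(\eta\circ\psi)$. This changes the map only on a compact subset of $A$. Pull back the Beltrami coefficient of $\eta\circ\psi$ to the full basin, extend by $0$, and integrate by a quasiconformal map $\phi_0$ fixing $\infty$. By Theorem~\ref{Thm:Known}(a) and \eqref{Eq:Count}, $\phi_0$ conjugates the new map to the Newton map $f$ of a polynomial. On each marked immediate basin, $f$ is conformally conjugate to $B_k$, and $[\alpha_k,1)$ represents the marked access.

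The Koenigs coordinate of $B_k$ is a branched covering $\D\to\C$. Normalize it to take the value $1$ at the critical point $0$. Its critical values are then $1,2,4,\dots$, and it sends $[\alpha_k,1)$ onto $(-\infty,0]$. Its inverse branch at $\alpha_k$ gives a univalent map
\[
\iota:\C\setminus[1,\infty)\to\phi_0(A),\qquad f(\iota(x))=\iota(x/2).
\]
By the argument with hyperbolic diameters in Section~\ref{Sec:Dynamics}, $S=\iota(\Sigma)\cup\{\infty\}$ is a spoke. We use these spokes for the marked basins in the definition of $X_0$. Their tails have the form $\iota(\Sigma\cap\{|x|>c2^t\})$.

\textbf{Topological surgery.} On each marked spoke use the coordinate $w=\chi\circ\iota^{-1}\in\Pi_1$, and define $G$ by $w\mapsto w-\log2$. Elsewhere put $G=f$. By \eqref{Eq:Conj}, $G=f$ near $\partial S\setminus\{\infty\}$. Since $G$ is also continuous at $\infty$, it is a modification of $f$. Let $\mu$ be obtained by spreading the Beltrami coefficient of $w$. It is $G$-invariant.

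\begin{lem}\label{Lem:Forward}
The coefficient $\mu$ satisfies the David condition. If $\phi_1$ integrates it, then $\phi_1\circ G\circ\phi_1^{-1}$ is rational.
\end{lem}

\begin{proof}
Let $z$ lie in a marked basin, and let $\iota(x)$ be the first point of its orbit in $X_0$. If $z\notin U_t$, then $|x|\le c2^t$ by (A2). By Lemma~\ref{Lem:Model}(c), $K_\mu(z)\le C_1t$ for a constant $C_1$. Thus $\{K_\mu>C_1t\}\subset U_t$, and Corollary~\ref{Cor:Area} gives \eqref{Eq:David}.

Outside a finite set, $G$ is a locally quasiconformal local homeomorphism preserving $\mu$. By Theorem~\ref{Thm:David}(a),(b), the map $\phi_1\circ G\circ\phi_1^{-1}$ is holomorphic outside a finite set. It is continuous, hence rational.
\end{proof}

\subsection*{From parabolic to attracting}
Now let $f=N_{pe^q}$ with $n\ge1$, and let $\cA_\infty$ be the basin of $\infty$. Let $T\ge M+2$ be a large real number.

\textbf{Topological surgery.} This step is a form of the plumbing of Cui and Tan Lei \cite{CT}. On each parabolic spoke use the Fatou coordinate $w=\iota^{-1}\in\Pi_M$ and the new coordinate
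\[
x=\chi^{-1}(w/T).
\]
Define $G_T$ on these spokes by $x\mapsto e^{-1/T}x$, and put $G_T=f$ elsewhere. By \eqref{Eq:Conj}, $G_T$ differs from $f$ only on the sets $\iota(\Pi_T)=\{x\in\Sigma\}$. Both maps send these sets into themselves, and the sets shrink to $\infty$ as $T\to\infty$. Thus $G_T$ is a modification of $f$, and
\begin{equation}\label{Eq:GT}
G_T\to f\quad\text{uniformly as }T\to\infty .
\end{equation}

\textbf{Straightening.} The Beltrami coefficient of $x$ does not satisfy the David condition, so we truncate it. For $R\ge0$, take this coefficient on $\{\|w\|<RT\}$ and $0$ on the rest of each parabolic spoke, and spread it. We obtain a coefficient $\mu_{T,R}$ of bounded dilatation. Let $\phi_{T,R}$ be the quasiconformal map that integrates it and fixes $0,1,\infty$. Then $\phi_{T,0}=\id$, and $\phi_{T,R}$ depends continuously on $R$ in the uniform metric. The map $\phi_{T,R}\circ f\circ\phi_{T,R}^{-1}$ is holomorphic outside $\phi_{T,R}(X_0)$.

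Let $\epsilon$ and $L$ be as in Proposition~\ref{Prop:Area}, and put $t_j=\lceil jT\rceil$ for $j\ge1$.

\begin{lem}\label{Lem:Star}
There is $\kappa>0$ such that the following holds for all large $T$. If $\phi=\phi_{T,R}$ satisfies $\dist(\phi,\id)\le\epsilon$ and $5\le j\le R-2$, then $(*)$ holds for $t=t_j$ and $t'=t_{j+1}$.
\end{lem}

Here and below we assume, as we may, that $\epsilon$ is less than a third of the distance from $\overline{V_{\nu+L_1}}$ to $\partial V_\nu$.

\begin{proof}
All conformal notions in this proof refer to the structure pulled back by $\phi$, and all constants are independent of $T$, $R$ and $j$. In the interior of a parabolic spoke, for $4T<\|w\|<RT$, the coordinate $x$ is conformal and $\|w\|=T\log|x|$.

We first bound the hyperbolic diameter of $V_{t'-L}$ in $V_t$. Let $V_a^*$ be $V_a$ with the $n$ sets $\iota(\Pi_{M+2})$ removed. By the definition of the tails, $V_a^*=g^{\circ(a-\nu)}(V_\nu^*)$. This, together with the formula for the parabolic tails, gives $\overline{V_{a+L_1}}\subset V_a$ for all $a\ge\nu$. The coefficient $\mu_{T,R}$ vanishes on the part of $V_a^*$ in the parabolic spokes, by Lemma~\ref{Lem:Model}(a). So $f^{\circ(a-\nu)}$ is conformal on $V_a^*\setminus\{\infty\}$ in the new structure too.

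For $t\le a\le t'-L-L_1$, consider two metrics on the shell $V_a\setminus V_{a+L_1}$. The metric $\rho_1$ is the pullback of the spherical metric by $\phi\circ f^{\circ(a-\nu)}$ on $V_a^*$, and is zero elsewhere. Its area is at most $4\pi$. The metric $\rho_2$ is $T|dx/x|$ in the interiors of the parabolic spokes, and is zero elsewhere. Its area is at most $2\pi nL_1T$. A curve crossing the shell satisfies one of the following.
\begin{itemize}
\item It stays in $V_a^*$. Then its image under $f^{\circ(a-\nu)}$ joins $\overline{V_{\nu+L_1}}$ to $\partial V_\nu$, so its $\rho_1$-length is at least $\epsilon$.
\item It stays in the interior of a parabolic spoke. Then its $\rho_2$-length is at least $L_1$.
\item It crosses a strip $M<|\im w|<M+2$, on which $\rho_2=|dw|$. Then its $\rho_2$-length is at least $2$.
\end{itemize}
Use the metric $\rho_1+\rho_2$ on the disjoint shells with $a=t,\ t+L_1,\dots$, whose number is comparable to $T$. Every curve from $V_{t'-L}$ to $\partial V_t$ has length at least $cT$, and the total area is at most $CT^2$. So the extremal length of these curves is bounded below. As $V_{t'-L}$ is connected, its hyperbolic diameter in $V_t$ is bounded.

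Next, in one parabolic spoke use the coordinate $\zeta=\log x$ on the square $Q=\{\|\zeta-\zeta_0\|<1\}$, where $\zeta_0=j+\frac12+\pi i$. In $Q$, the set $V_a$ is $\{\re\zeta>(a+c_0)/T\}$. For large $T$, the disk $|\zeta-\zeta_0|<1/4$ lies in $Z_t\setminus Z_{t'}$, and $\partial V_t$ contains a point with $|\zeta-\zeta_0|\le1/2$. By Koebe's theorem on $Q$, this disk contains a hyperbolic disk of $V_t$ of definite radius about $\zeta_0$. Finally, $\zeta_0+3/4$ lies in $V_{t'-L}$, and it is at bounded hyperbolic distance from $\zeta_0$ in $Q\cap\{\re\zeta>j+1/8\}\subset V_t$. Together with the diameter bound, this gives $(*)$.
\end{proof}

\begin{lem}\label{Lem:Uniform}
There are $C,\alpha>0$ such that, for all large $T$ and all $R$ with $\dist(\phi_{T,R},\id)\le\epsilon$, the inverse map $\phi_{T,R}^{-1}$ satisfies \eqref{Eq:David}.
\end{lem}

\begin{proof}
Write $\phi=\phi_{T,R}$. If the orbit of $z\in\cA_\infty$ first enters $X_0$ at $\iota(w)$, then by Lemma~\ref{Lem:Model} the dilatation of $\phi$ at $z$ is at most $C_0(5+\min(\|w\|/T,R))$. For $j\ge5$, let $E_j$ be the set where this dilatation exceeds $C_0(j+6)$. It is empty if $j+1\ge R$. Otherwise $E_j\subset U_{t_j}$ by (A2), and Proposition~\ref{Prop:Area} with Lemma~\ref{Lem:Star} gives
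\[
\Area\phi(E_j)\le\Area\phi(U_{t_j})\le4\pi\theta^{\,j-5}.
\]
The dilatation of $\phi^{-1}$ at $\phi(z)$ equals that of $\phi$ at $z$ almost everywhere, and the lemma follows.
\end{proof}

We now remove the hypothesis on $\dist(\phi_{T,R},\id)$. Let $h$ be a quasiconformal map fixing $\infty$, with dilatation $K_h$. Let $D\subset\C$ be a bounded disk and $E$ a measurable set. The Cauchy--Schwarz inequality gives, with Euclidean areas,
\begin{equation}\label{Eq:CS}
\int_{D\cap h^{-1}(E)}|\bar\partial h|\le\Big(\int_DK_h\Big)^{1/2}\,|E\cap h(D)|^{1/2}.
\end{equation}

\begin{lem}\label{Lem:Close}
As $T\to\infty$, we have $\sup_{R\ge0}\dist(\phi_{T,R},\id)\to0$.
\end{lem}

\begin{proof}
Suppose not. By continuity in $R$, there are $0<\epsilon'\le\epsilon$ and sequences $T_i\to\infty$ and $R_i$ with $\dist(\phi_{T_i,R_i},\id)=\epsilon'$. Put $h_i=\phi_{T_i,R_i}^{-1}$, so that $\dist(h_i,\id)=\epsilon'$ too. By Lemma~\ref{Lem:Uniform} and Theorem~\ref{Thm:David}(c), we may assume that $h_i$ converges uniformly to a homeomorphism $h$ fixing $0,1,\infty$.

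The coordinate $x$ is holomorphic where $\|w\|<2T$. So, by (A2), $\mu_{T_i,R_i}$ vanishes outside $E_i=U_{\lceil T_i\rceil}$ for large $i$. Hence $\bar\partial h_i$ vanishes outside $h_i^{-1}(E_i)$. By (A3), $\Area E_i\to0$. For each bounded disk $D$, the sets $h_i(D)$ are uniformly bounded, and the integrals $\int_DK_{h_i}$ are bounded by Lemma~\ref{Lem:Uniform}. Now \eqref{Eq:CS} shows that $\bar\partial h_i\to0$ in $L^1(D)$. By Weyl's lemma $h$ is conformal, so $h=\id$. This contradicts $\dist(h,\id)=\epsilon'$.
\end{proof}

\begin{lem}\label{Lem:Inverse}
For every large $T$ there is a David homeomorphism $h_T$ fixing $\infty$ such that
\begin{enumerate}[(a)]
\item $h_T^{-1}\circ G_T\circ h_T$ is rational;
\item $x\circ h_T$ is conformal on $h_T^{-1}(\operatorname{int}S)$ for each parabolic spoke $S$;
\item $\bar\partial h_T=0$ almost everywhere outside $h_T^{-1}(\cA_\infty)$.
\end{enumerate}
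Moreover, $h_T\to\id$ uniformly as $T\to\infty$.
\end{lem}

\begin{proof}
Fix a large $T$. By Lemmas~\ref{Lem:Uniform} and~\ref{Lem:Close} and Theorem~\ref{Thm:David}(c), the maps $\phi_{T,R}^{-1}$ converge uniformly, along a sequence $R\to\infty$, to a David homeomorphism $h_T$. Then $\phi_{T,R}\to h_T^{-1}$ uniformly, and the last assertion follows from Lemma~\ref{Lem:Close}.

On any compact subset of $\C$, for large $R$, the map $G_T$ is quasiregular and preserves $\mu_{T,R}$. So $h_T^{-1}\circ G_T\circ h_T$ is, locally in $\C$, a uniform limit of holomorphic maps. It is continuous at $\infty$, which proves (a). Likewise $x\circ h_T$ is locally a limit of conformal maps, which proves (b).

Let $Q\subset\cA_\infty$ be compact and let $D$ be a bounded disk. The support of a test function in $D\setminus h_T^{-1}(Q)$ misses $\phi_{T,R}(Q)$ for large $R$. Apply \eqref{Eq:CS} to $\phi_{T,R}^{-1}$ with $E=\cA_\infty\setminus Q$, and pass to the distributional limit. We obtain
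\[
\int_{D\setminus h_T^{-1}(Q)}|\bar\partial h_T|\le C\,\Area(\cA_\infty\setminus Q)^{1/2},
\]
with $C$ independent of $Q$. Letting $Q$ exhaust $\cA_\infty$ proves (c).
\end{proof}

\section{Proof of Main Theorem~\ref{Thm:Main}}\label{Sec:Proof}

We begin with an observation common to both parts. Let $G$ be a modification of a Newton map $f$. Suppose that $\tilde f=\phi\circ G\circ\phi^{-1}$ is rational, where $\phi$ is a homeomorphism fixing $\infty$. Points outside the modified spokes have the same preimages under $G$ and $f$. So $\deg\tilde f=d$, and $G$ has the same degree as $f$ on each immediate basin of $f$. The backward orbit of $\infty$ is also the same for $G$ and $f$. If $\tilde f$ is a Newton map, then both Julia sets are the closures of the backward orbits of $\infty$, and hence
\begin{equation}\label{Eq:Julia}
\phi(J(f))=J(\tilde f).
\end{equation}

\begin{proof}[Proof of part (I)]
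Let $\phi_0$, $f$ and $G$ be as in the first surgery of Section~\ref{Sec:Surgery}. Let $\phi_1$ be given by Lemma~\ref{Lem:Forward}, normalized to fix $\infty$. Put
\[
\tilde f=\phi_1\circ G\circ\phi_1^{-1},\qquad\phi=\phi_1\circ\phi_0 .
\]
By Theorem~\ref{Thm:David}(b), $\phi$ is David. By construction it conjugates $N_p$ to $\tilde f$ outside $\cA^\circ$, and $\bar\partial\phi=0$ almost everywhere outside $\cA$.

The finite fixed points of $\tilde f$ are the images of the $d-n$ unmarked roots. Their multipliers are unchanged, because $\phi$ is conformal near them. By Theorem~\ref{Thm:Known}(a) and \eqref{Eq:Count}, $\tilde f=N_{\tilde pe^{\tilde q}}$ with $\deg\tilde q=n$. By \eqref{Eq:Julia}, $\phi$ maps $J(N_p)$ onto $J(\tilde f)$.

The images of the $n$ marked immediate basins are therefore invariant Fatou components of $\tilde f$. Orbits in them tend to $\infty$, so they are all the immediate basins of $\infty$, and $\phi(\cA)$ is the full basin. In a marked spoke, the marked access is represented by $\iota((-\infty,0])$. The dynamical access is represented by the image under $\phi_1$ of the forward invariant curve $\{w\in(-\infty,-2]\}$. Both curves tend to $\infty$ within the spoke, which is a closed Jordan domain, so they are homotopic. Thus $\phi$ is a surgery map.

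Suppose that $N_p$ is postcritically finite. Then it is conjugate to a power map on each immediate basin, so a critical orbit that enters a marked immediate basin enters at the root $\xi$. Since $\eta(0)=0$, and $G$ has the same critical points as $f$, the only critical point of $\tilde f$ in the corresponding immediate basin of $\infty$ is $\phi(\xi)$. Orbits are unchanged until they enter $\cA^\circ$. Hence $\tilde f$ is postcritically minimal.
\end{proof}

\begin{proof}[Proof of part (II)]
Let $f=N_{pe^q}$. For large $m$, define $T$ by $e^{-1/T}=(m-1)/m$, so that $T\to\infty$ with $m$. Write $h_m$ for the map $h_T$ of Lemma~\ref{Lem:Inverse}, and put $f_m=h_m^{-1}\circ G_T\circ h_m$. This is a rational function of degree $d$.

It has $d$ finite fixed points. Of these, $d-n$ come from the roots of $p$, and they keep their multipliers by Lemma~\ref{Lem:Inverse}(c). The other $n$ come from the points $x=0$ of the parabolic spokes, and they have multiplier $(m-1)/m$ by Lemma~\ref{Lem:Inverse}(b). By Theorem~\ref{Thm:Known}(a) and \eqref{Eq:Count}, $f_m=N_{p_m}$ for a polynomial $p_m$ whose $n$ new roots have multiplicity $m$. Mark these roots, with the accesses given by the invariant curves $h_m^{-1}(\{x\in(-\infty,0]\})$.

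Under $G_T$, every orbit in $\cA_\infty$ enters a parabolic spoke and converges to its point $x=0$, and no other orbit does so. Hence $h_m^{-1}(\cA_\infty)$ is the union of the marked basins. By \eqref{Eq:Julia}, $h_m$ maps $J(N_{p_m})$ onto $J(f)$, and so it maps the marked immediate basins onto the immediate basins of $\infty$. Outside the latter, $G_T=f$. This gives (a) and (b) of Definition~\ref{Def:Surgery}, and Lemma~\ref{Lem:Inverse}(c) gives (c). The curves $\{x\in(-\infty,0]\}$ lie in the parabolic spokes, so they represent the dynamical accesses, which gives (d).

Finally, $h_m\to\id$ by Lemma~\ref{Lem:Inverse}, and then $N_{p_m}\to f$ by \eqref{Eq:GT}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:LC}]
For constant $q$ this is \cite[Theorem~1.1]{WYZ}. Otherwise $h_m^{-1}(A)$ is the immediate basin of a root of $p_m$, on which $N_{p_m}$ has the same degree as $N_{pe^q}|_A$. Since $h_m$ is a homeomorphism of the sphere, the polynomial case applies.
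\end{proof}

\end{document}
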